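\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Zeroes of harmonic polynomials]{How many zeroes can a harmonic polynomial have? A bound linear in the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If $p$ and $q$ are polynomials of degrees $n>m\geq 1$, then the equation $p(z)=\overline{q(z)}$ has at most $n^2$ solutions. Since the work of Wilmshurst, the true bound has been expected to be linear in $n$ for fixed $m$, and Khavinson and \'Swi\k{a}tek confirmed this for $m=1$. We prove it for every $m$. The number of solutions is at most $2m(n-1)+n+Cm^Cn^{2/3}\log^2 n$ with an absolute constant $C$, and the main term is the bound conjectured by Lee, Lerario and Lundberg. The proof moves the count to a Riemann surface, on which the Bezoutian of $q$ singles out an anti-holomorphic reflection. As an application, the maximal valence is of order $mn$ once $n$ exceeds a fixed polynomial in $m$.
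\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

A polynomial of degree $n$ has $n$ zeroes, but this count is lost as soon as one subtracts the conjugate of a second polynomial. Let $p$ and $q$ be complex polynomials of degrees $n>m\geq 1$ and consider the harmonic polynomial
\[
h(z)=p(z)-\overline{q(z)}.
\]
Closely related equations govern the number of images produced by a gravitational lens \cite{KN} and the connectivity of quadrature domains \cite{LM}. We write $V(n,m)$ for the largest possible number of distinct zeroes of $h$. The problem of estimating this maximal valence goes back to Sheil-Small (see \cite{SS}). Our purpose is to show that $V(n,m)$ grows linearly in $n$ for each fixed $m$.

Wilmshurst \cite{Wil} proved that $V(n,m)\leq n^2$, with equality for $m=n-1$. He conjectured that $V(n,m)\leq 3n-2+m(m-1)$. The first case of this conjecture is the following theorem \cite{KS}, which Geyer \cite{Gey} showed to be sharp.

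\begin{thm*}[Khavinson and \'Swi\k{a}tek]
If $\deg p=n>1$, then $p(z)-\bar z$ has at most $3n-2$ zeroes.
\end{thm*}

Lee, Lerario and Lundberg \cite{LLL} disproved Wilmshurst's conjecture for $m=n-3$ and proposed instead that
\begin{equation}\label{eq:LLL}
V(n,m)\leq 2m(n-1)+n.
\end{equation}
Further examples and lower bounds appear in \cite{HLLM,KLS,Lun}. The prediction shared by the two conjectures, linear growth in $n$, has remained open. To our knowledge, no bound of the form $o(n^2)$ was available even for $m=2$; the latest account of the problem known to us is \cite{Lun}. The difficulty is easy to describe. For $m=1$ the sense-reversing zeroes are attracting fixed points of $\overline p$, and by Fatou's argument each of them attracts a critical point of its own. For $m\geq2$ one has to iterate the $m$-valued function $q^{-1}\circ\overline p$. A critical point then has a whole tree of orbits, and these may end at many different zeroes.

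Our proof has two ingredients. The first is a passage to a Riemann surface, which resembles the way in which Shamovich and Vinnikov \cite{SV} count the zeroes of a polynomial in a quadrature domain. They leave the plane for a Riemann surface with an anti-holomorphic involution, which carries both the polynomial and its conjugate. There the signature of a Bezoutian is a winding number, and the count is read from the negative index. In our problem the signed number of zeroes is the winding number $n$, so again everything depends on the negative part. The surface is
\[
X=\{(z,w)\in\C^2 \mid q(w)=\overline{p(z)}\}.
\]
If $p$ were equal to $q$, the exchange of $z$ and $w$ would be an involution of $X$. In general there is no involution, hence no Hermitian Bezout matrix, and the theorems of \cite{SV} cannot be quoted. What survives is a partially defined reflection $\tau(z,w)=(w,z')$, with $z'$ close to $z$. It is single-valued because the Bezoutian of $q$ does not vanish near $(z,z)$. Over the critical points of $p$ there are at most $m(n-1)$ points of $X$, which is exactly the number that \eqref{eq:LLL} calls for.

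The second ingredient is Fatou's argument, which was brought into the subject in \cite{KS}. We apply it to $\tau$, by growing a linearizing disc around each negative zero until it meets a critical point. The disc may leave the domain of $\tau$ first, and most of the work lies in showing that this is rare. The outcome is Theorem \ref{thm:main}:

\begin{thm*}
There is an absolute constant $C$, such that for all $n>m\geq1$
\[
V(n,m)\leq 2m(n-1)+n+Cm^C\,n^{2/3}\log^2 n.
\]
\end{thm*}

This settles the question of linear growth, with a constant that is polynomial in $m$, and it proves \eqref{eq:LLL} to leading order for each fixed $m$. We do not prove the exact inequality \eqref{eq:LLL}.

\textbf{Structure of the paper} In Section \ref{sec:prelim} we reduce the problem to counting negative zeroes, quote the distortion theorems that we need, and study the behavior of a polynomial on concentric shells.

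Section \ref{sec:reflection} constructs the reflection $\tau$ and the linearizing discs, and shows that these discs are disjoint on $X$.

Section \ref{sec:main} bounds the two kinds of zeroes for which Fatou's argument fails (Propositions \ref{prop:stopped} and \ref{prop:long}) and deduces the main theorem.

In Section \ref{sec:valence} we compare the theorem with examples that have at least $mn$ zeroes.

\section{Harmonic Polynomials and Shells}\label{sec:prelim}

The letter $C$ denotes absolute constants that may change from line to line, and $A\lesssim B$ means that $A\leq Cm^CB$. We write $\D(z,t)$ for the open disc with center $z$ and radius $t$, and $\D_t=\D(0,t)$. We fix
\[
\eps=\frac1{10m},\qquad \theta=\frac1{3200m^2}.
\]

By \cite{Wil} the zero set of $h$ is finite. The Jacobian of $h$ is $|p'|^2-|q'|^2$. We say that $h$ is \emph{regular} if neither the Jacobian nor $p'$ vanishes at a zero of $h$. A zero is then called \emph{positive} or \emph{negative}, according to the sign of the Jacobian. Reductions to the regular case are standard (compare \cite{KS}), but we include a proof.

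\begin{lem}\label{lem:regular}
There exists $\omega\in\C$, such that $h-\omega$ is regular and has at least as many zeroes as $h$.
\end{lem}
\begin{proof}
Surround the zeroes of $h$ by small disjoint discs. By Sard's theorem, $h-\omega$ and $h+\omega$ are both regular for almost every $\omega$. It suffices to find such an $\omega$ for which the two functions together have at least two zeroes in each disc. If the winding number of $h$ around a zero $a$ is not $0$, then every small $\omega$ will do for this disc.

Suppose that the winding number is $0$. The lowest homogeneous term of $h$ at $a$ is $\alpha(z-a)^k-\overline{\beta(z-a)^k}$, and necessarily $|\alpha|=|\beta|$. Its values therefore fill a line $L_a$ through the origin. Rotate the target so that $L_a=i\R$. In a suitable holomorphic coordinate $w$ centered at $a$, we then have $\im h=\im w^k$ and $\re h=o(|w|^k)$. Fix a small $w_0>0$. Since $a$ is isolated, $\re h(w_0)\neq0$.

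Let $\omega$ tend to $0$ in a closed sector that meets $L_a$ only at the origin. Changing the sign of $\omega$ if necessary, assume that $\re\omega$ has the sign of $\re h(w_0)$. On the path $w=(t+i\im\omega)^{1/k}$, $0\leq t\leq w_0^k$, we have $\im h=\im\omega$, while $\re h$ moves from $o(|\omega|)$ to $\re h(w_0)+o(1)$. Hence $h-\omega$ has a zero in the disc. If $h-\omega$ is regular, it has a second one, because the signs add up to $0$. It remains to choose a sector that avoids all of the finitely many lines $L_a$.
\end{proof}

Until the end of Section \ref{sec:main} we assume that $h$ is regular. Let $N_+$ and $N_-$ be the numbers of its positive and negative zeroes. The signature $N_+-N_-$ is the winding number of $h$ on a large circle, which is $n$. Therefore,
\begin{equation}\label{eq:signature}
\#h^{-1}(0)=n+2N_-.
\end{equation}

We will use two classical theorems on a holomorphic function $\varphi$ in $\D(\zeta,t)$.
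\begin{itemize}
\item (Koebe, \cite[Chapter 1]{Hay}) If $\varphi$ is injective, then its image contains the disc $\D(\varphi(\zeta),t|\varphi'(\zeta)|/4)$. Moreover, $|\varphi(\xi)-\varphi(\zeta)|\leq4|\xi-\zeta||\varphi'(\zeta)|$ for $|\xi-\zeta|\leq t/2$.
\item (Hayman, \cite[Theorem 5.1]{Hay}) If $\varphi$ has no zeroes and takes each value at most $k$ times, then $t|\varphi'(\zeta)|\leq4k|\varphi(\zeta)|$.
\end{itemize}

For $c\in\C$ and $j\in\Z$, the \emph{shell} with center $c$ and size $e^j$, and its enlargement, are
\[
S=\{e^j\leq|z-c|<e^{j+1}\},\qquad S^*=\{\tfrac12e^j\leq|z-c|\leq4e^j\}.
\]
Given a non-constant polynomial $F$, let $x$ run over its zeroes with multiplicities and set
\[
k(F,S)=\#\{x \mid |x-c|\leq e^j\},\qquad
\nu(F,S)=\sum_{x\neq c}\min\left(\frac{|x-c|}{e^j},\frac{e^j}{|x-c|}\right).
\]
If we sum $\nu(F,S)$ over all shells with center $c$, each zero contributes at most $3$. Thus
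\begin{equation}\label{eq:few}
\nu(F,S)\geq\theta\ \text{ for at most }\ 3\deg F/\theta\ \text{ shells with center } c.
\end{equation}
On the other shells $F$ behaves like a monomial.

\begin{lem}\label{lem:monomial}
Assume that $\nu(F,S)<\theta$ and let $k=k(F,S)$. Then $F$ has no zeroes in $S^*$, and for $z\in S^*$
\[
\left|(z-c)\frac{F'(z)}{F(z)}-k\right|\leq8\theta,\qquad
\bigl|\log|F(z)|-k\log|z-c|-\beta\bigr|\leq8\theta,
\]
where the number $\beta$ depends only on $F$, $c$ and $k$.
\end{lem}
\begin{proof}
Put $t_x=(x-c)/(z-c)$ for the $k$ zeroes nearest to $c$, and $t_x=(z-c)/(x-c)$ for the others. Then $\sum|t_x|\leq4\theta$ and $F(z)=\gamma(z-c)^k\prod(1-t_x)$, where $\gamma$ depends only on $F$, $c$ and $k$. Each factor $1-t_x$ contributes at most $2|t_x|$ to either error.
\end{proof}

For a polynomial of degree $n$ the bound \eqref{eq:few} is too weak for us. We improve it by keeping only the shells on which $p$ can vary slowly. A shell $S$ with center $c$ and size $e^j$ is \emph{slow} if $S^*$ contains a path of diameter at least $\theta e^j$, on which $p-p(c)$ does not vanish and has a continuous logarithm whose range has diameter at most $1$. It is \emph{critical} if it is slow and $\nu(p-p(c),S)\geq\theta$.

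\begin{lem}\label{lem:slow}
\begin{enumerate}
\item If $z\in S$ and $p$ is injective on $\D(z,20\theta e^j)$, then $S$ is slow.
\item The number of critical shells with a given center is $\lesssim\log^2n$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $F=p-p(c)$. While dealing with a single shell, we may assume that $c=0$ and $j=0$.

(1) The given disc contains two disjoint discs of radius $10\theta$, and $F$ has no zeroes in one of them. On a segment of length $\theta$ with midpoint at the center of that disc, Koebe's theorem gives $|F'/F|\leq4/(9\theta)$. This segment is the required path.

(2) Let $S$ be critical and write $k=k(F,S)$, $\nu=\nu(F,S)$. We first show that
\begin{equation}\label{eq:growth}
k\leq C(1+\nu)\theta^{-1}\log n.
\end{equation}
Call a zero $x$ of $F$ near if $1/8\leq|x|\leq8$. There are $N\leq8\nu$ near zeroes. Put $\delta=\theta/(20(N+1))$. Following Cartan (see \cite[Chapter I]{Lev}), call a point bad if, for some $i\geq1$, the closed disc of radius $i\delta$ around it contains at least $i$ near zeroes. By the Vitali covering lemma, the bad points are covered by the fivefold enlargements of a disjoint family of such discs. The diameters of these enlargements add up to at most $10N\delta<\theta/2$. So the path in the definition of a slow shell contains a point $z_*$ that is not bad.

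The $i$-th closest near zero is at distance more than $i\delta$ from $z_*$. We have
\[
\frac{F'(z)}{F(z)}-\frac kz=\sum_{|x|\leq1}\frac{x}{z(z-x)}+\sum_{|x|>1}\frac1{z-x}.
\]
On the disc $|z-z_*|\leq\delta/2$, the near zeroes contribute at most $C\delta^{-1}\sum_{i\leq n}1/i$ to the right-hand side, and the other zeroes contribute at most $C\nu$. Suppose that \eqref{eq:growth} fails with a sufficiently large constant. Then $|F'/F-k/z_*|\leq k/(2|z_*|)$ on this disc, and on its boundary
\[
|\log F(z)-\log F(z_*)|\geq k\delta/16>1.
\]
The path passes through $z_*$ and has to leave the disc, so this is a contradiction. We have proved \eqref{eq:growth}.

Since $\nu\geq\theta$, it follows that $\nu\geq\alpha k$, where $1/\alpha=C\theta^{-2}\log n$. Now let $j$ vary. We always have $1\leq k\leq n$, because $F(c)=0$. Fix a power of two $L\leq n$ and consider the shells with $L\leq k<2L$. A critical one satisfies $\nu\geq\alpha L$.

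The $2L$ zeroes nearest to $c$ (all zeroes, if $n\leq2L$) contribute at most $6L$ to the sum of $\nu$ over all shells. Hence their contribution reaches $\alpha L/2$ on at most $12/\alpha$ shells. If there are other zeroes, then the shells under consideration have a largest size $e^{j_*}$, and those zeroes are farther than $e^{j_*}$ from $c$. They contribute at most $ne^{j-j_*}$ to $\nu$, which reaches $\alpha L/2$ on at most $1+\log(2n/\alpha)$ shells. Thus each $L$ accounts for $\lesssim\log n$ critical shells, and there are at most $1+\log_2n$ values of $L$.
\end{proof}

\section{Bezoutians and Reflections on Riemann Surfaces}\label{sec:reflection}

Let $\cC_0$ consist of the critical points of $q$ and one more arbitrary point, which serves only to make the set non-empty. Define
\[
\cC_{i+1}=\cC_i\cup\{w \mid q(w)=\overline{p(c)}\text{ for some }c\in\cC_i\},\qquad i=0,1.
\]
Then $\#\cC_0\leq m$ and $\#\cC_2\lesssim1$. We write $d(z)=\dist(z,\cC_1)$. For $z\notin\cC_0$, let $U(z)$ be the closed disc with center $z$ and radius $5\eps\dist(z,\cC_0)$.

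The Bezoutian of $q$ and $1$ is the polynomial
\[
b(u,v)=\frac{q(u)-q(v)}{u-v}=\int_0^1q'(v+t(u-v))\,dt.
\]
The next lemma is a weak form of the theorem of Alexander and Kakeya (see \cite{Mar}).

\begin{lem}\label{lem:bezoutian}
The Bezoutian $b$ has no zeroes in $U(z)\times U(z)$. In particular, $q$ is injective on $U(z)$.
\end{lem}
\begin{proof}
Factoring $q'$, we get $|q'(u)/q'(z)-1|\leq(1+\frac1{2m})^{m-1}-1<1$ for $u\in U(z)$. Integration over a segment gives $|b(u,v)/q'(z)-1|<1$.
\end{proof}

The set $X=\{(z,w)\mid q(w)=\overline{p(z)}\}$ is a complex algebraic curve in the coordinates $z$ and $\bar w$. Its singularities will play no role. It has at most $m$ points over each $z$, and $a$ is a zero of $h$ precisely when $(a,a)\in X$.

Let $(z,w)\in X$ with $z\notin\cC_0$. By Lemma \ref{lem:bezoutian}, there is at most one $z'\in U(z)$, such that $(w,z')\in X$. When it exists, we define the \emph{reflection} of $(z,w)$ to be
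\[
\tau(z,w)=(w,z').
\]

The following lemma is the usual proof of Fatou's theorem \cite[\S8]{Mil}, written for our equation.

\begin{lem}\label{lem:linearizer}
Let $a$ be a negative zero and $\lambda=|p'(a)/q'(a)|\in(0,1)$. There exists a function $\psi$, continuous on $\overline{\D_1}$ and holomorphic in $\D_1$, such that $\psi(0)=a$, $\psi'(0)\neq0$, and
\begin{equation}\label{eq:functional}
q(\psi(\lambda\bar\zeta))=\overline{p(\psi(\zeta))}.
\end{equation}
Furthermore, $p'(\psi(\zeta_*))=0$ for some $\zeta_*$ with $|\zeta_*|=1$.
\end{lem}
\begin{proof}
Let $g$ be the anti-holomorphic germ of $q^{-1}\circ\overline p$ that fixes $a$. By Koenigs' theorem, $g\circ g$ is multiplication by $\lambda^2$ in some local coordinate $\zeta$. The germ $g$ commutes with this map, so it is a multiple of $\bar\zeta$. After a rotation of the coordinate it equals $\lambda\bar\zeta$. This gives a germ $\psi$ that satisfies \eqref{eq:functional}.

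Let $\D_R$ be the largest disc to which $\psi$ extends holomorphically with $p'\circ\psi\neq0$. If $R=\infty$, then by \eqref{eq:functional} the maximum modulus $M(t)$ of $\psi$ satisfies $M(t)^n=O(M(t)^m)$, which is impossible. We rescale so that $R=1$.

The left-hand side of \eqref{eq:functional} is defined in $\D_{1/\lambda}$, so $p\circ\psi$ extends holomorphically across the unit circle. Hence $\psi$ is bounded, and its cluster set at each boundary point is connected and finite. Thus $\psi$ extends continuously. If $p'\circ\psi$ had no zeroes on the circle, the local inverses of $p$ would continue $\psi$ to a larger disc, on which $p'\circ\psi\neq0$.
\end{proof}

From now on we consider only negative zeroes $a\notin\cC_1$. We attach the index $a$ to the associated objects when needed. Put $s=1-\lambda$, and let $r$ be the largest number in $(0,\lambda]$, such that
\begin{equation}\label{eq:admissible}
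sr\,|\psi'(\zeta)|\leq\eps\,d(\psi(\zeta))\qquad\text{for all }|\zeta|\leq r.
\end{equation}
This number exists, since $d(a)>0$. The function $d$ is $1$-Lipschitz. So Gronwall's inequality along segments shows that $\psi$ omits $\cC_1$ on $\overline{\D_r}$, and that
\begin{equation}\label{eq:close}
|\psi(\xi)-\psi(\zeta)|\leq3\eps\,d(\psi(\zeta))\qquad\text{if }\ \zeta,\xi\in\overline{\D_r},\ |\xi-\zeta|\leq2sr.
\end{equation}
In particular, $\psi(\xi)\in U(\psi(\zeta))$ for such a pair. Note that $\xi=\lambda^2\zeta$ is always allowed. Finally, we set
\[
\rho=r/\lambda\leq1,\qquad\Omega=\psi(\D_\rho),\qquad\Psi(\zeta)=(\psi(\zeta),\psi(\lambda\bar\zeta))\in X.
\]

\begin{prop}\label{prop:disjoint}
\begin{enumerate}
\item The maps $\Psi_a\colon\overline{\D_{r_a}}\to X$ are injective and have pairwise disjoint images. In particular, $\psi$ takes each value at most $m$ times in $\D_r$.
\item A point of $\C$ lies in at most $m^2$ of the sets $\Omega_a$, and in at most $m^3$ of the sets $q(\Omega_a)$.
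\item The functions $p\circ\psi$ and $\psi$ are injective on each open disc of radius at most $s\rho$ contained in $\D_\rho$. This applies to $\D(\zeta,s\rho)$ whenever $|\zeta|\leq r$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By \eqref{eq:close} we have $\tau(\Psi(\zeta))=\Psi(\lambda\bar\zeta)$ for $|\zeta|\leq r$. The iterates of $\Psi_a(\zeta)$ under $\tau$ thus converge to $(a,a)$. Since $\tau$ does not depend on $a$, the images are disjoint. If $\Psi(\zeta)=\Psi(\xi)$, then $\psi(\lambda^{2l}\zeta)=\psi(\lambda^{2l}\xi)$ for all $l$. As $\psi'(0)\neq0$, this forces $\zeta=\xi$.

(2) Let $z=\psi_a(\zeta)$ with $|\zeta|<\rho_a$. Then $\Psi_a(\lambda_a\bar\zeta)=(w,z')$, where both $(z,w)$ and $(w,z')$ belong to $X$. Given $z$, there are at most $m^2$ such pairs $(w,z')$, and by (1) each pair determines $a$. The second claim follows, since $\deg q=m$.

(3) Suppose that $p\circ\psi$ takes the same value at two points of such a disc. By \eqref{eq:functional}, their images $\zeta,\xi\in\D_r$ under $u\mapsto\lambda\bar u$ satisfy $q(\psi(\zeta))=q(\psi(\xi))$ and $|\xi-\zeta|\leq2sr$. Now \eqref{eq:close} and Lemma \ref{lem:bezoutian} give $\psi(\zeta)=\psi(\xi)$. Repeating the argument gives $\psi(\lambda\bar\zeta)=\psi(\lambda\bar\xi)$, so $\zeta=\xi$ by (1). The last claim holds because $r+s\rho=\rho$.
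\end{proof}

\begin{cor}\label{cor:packing}
Let $S$ be a shell of size $e^j$ and let $0<\eta\leq1$. At most $25m^2\eta^{-2}$ of the sets $\Omega_a$ contain a disc of radius $\eta e^j$ centered at a point of $S^*$.
\end{cor}
\begin{proof}
These discs lie in one disc of radius $5e^j$ and cover each point at most $m^2$ times. Compare the areas.
\end{proof}

\section{Main Result}\label{sec:main}

We say that a negative zero $a\notin\cC_1$ is \emph{stopped} if $r<\lambda$, and \emph{free} if $r=\lambda$. We begin with the stopped zeroes. Each of them produces a large disc in $\Omega_a$, and the point is that such a disc can be found in one of a few shells.

\begin{prop}\label{prop:stopped}
The number of stopped zeroes is $\lesssim\log^2n$.
\end{prop}
\begin{proof}
Call a shell $S$ with center in $\cC_2$ \emph{marked} if it is critical, or if
\[
\nu\bigl(q-\overline{p(\tilde c)},S\bigr)\geq\theta\quad\text{for some }\tilde c\in\cC_2.
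\]
By \eqref{eq:few} and Lemma \ref{lem:slow}, there are $\lesssim\log^2n$ marked shells. Say that $a$ \emph{occupies} a shell $S$ of size $e^j$ if $\Omega_a$ contains a disc of radius $20\theta e^j$, centered in $S$, on which $p$ is injective. An occupied shell is slow by Lemma \ref{lem:slow}, and it is occupied by $\lesssim1$ zeroes by Corollary \ref{cor:packing}. It is therefore enough to prove that a stopped zero that occupies no marked shell occupies a shell from a fixed list of length $\lesssim1$. Let $a$ be such a zero.

\textbf{Step 1: The orbit slows down.} By the maximality of $r$, equality holds in \eqref{eq:admissible} at some point $\zeta_0$. Set
\[
\zeta_{l+1}=\lambda\bar\zeta_l,\qquad z_l=\psi(\zeta_l),\qquad v_l=sr\lambda^l|\psi'(\zeta_l)|.
\]
Differentiation of \eqref{eq:functional} gives
\begin{equation}\label{eq:velocity}
|p'(z_l)|\,v_l=|q'(z_{l+1})|\,v_{l+1}.
\end{equation}
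By Proposition \ref{prop:disjoint}(3) and Koebe's theorem,
\begin{equation}\label{eq:disc}
\D(z_l,v_l/4)\subset\Omega,\quad\text{and $p$ is injective on this disc.}
\end{equation}
Let $c$ be a point of $\cC_1$ nearest to $z_0$ and put $\sigma_l=v_l/|z_l-c|$, so that $\sigma_0=\eps$. We apply Hayman's theorem to $\psi-c$ in $\D(\zeta_l,r(1-\lambda^l))\subset\D_r$ and get
\[
\sigma_l\leq\frac{4ms\lambda^l}{1-\lambda^l}\leq\frac{4m}l,\qquad l\geq1.
\]
Hence $\sigma_K\leq\eps/2$ for $K=80m^2$. Up to the first even index at which $\sigma_l\leq\eps/2$, there are at most $K/2$ ratios $\sigma_{l+2}/\sigma_l$ with $l$ even, and their product is at most $1/2$. Since $(1-1/K)^{K/2}\geq1/2$, there exists $l$ with
\begin{equation}\label{eq:drop}
\sigma_l>\eps/2,\qquad\sigma_{l+2}\leq(1-1/K)\,\sigma_l.
\end{equation}

\textbf{Step 2: Four monomials.} Write $z=z_l$, $w=z_{l+1}$ and $z'=z_{l+2}$. Let $c'\in\cC_2$ be a solution of $q(c')=\overline{p(c)}$ nearest to $w$, and consider
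\[
F_1=p-p(c),\quad F_2=q-\overline{p(c)},\quad F_3=p-p(c'),\quad F_4=q-\overline{p(c')}.
\]
Since $(z,w)$ and $(w,z')$ lie on $X$, we have
\begin{equation}\label{eq:values}
|F_1(z)|=|F_2(w)|,\qquad|F_3(w)|=|F_4(z')|.
\end{equation}
We will see in a moment that these values are not $0$. Put
\begin{align*}
E_1&=\left|\frac{(z-c)F_1'(z)}{F_1(z)}\right|,& E_2&=\left|\frac{(w-c')F_2'(w)}{F_2(w)}\right|,\\
E_3&=\left|\frac{(w-c')F_3'(w)}{F_3(w)}\right|,& E_4&=\left|\frac{(z'-c)F_4'(z')}{F_4(z')}\right|.
\end{align*}

Let $S$ be the shell with center $c$ that contains $z$. By \eqref{eq:close}, $z'\in S^*$. By \eqref{eq:disc} and \eqref{eq:drop}, $a$ occupies $S$. So $S$ is slow and not marked, and Lemma \ref{lem:monomial} applies on $S$ to $F_1$ and $F_4$. In particular, the values in \eqref{eq:values} are not $0$, and $w\neq c'$. Since $F_1(c)=0$, we also get $E_1\geq1/2$. On the other hand, $E_2\leq m$, because $c'$ is a zero of $F_2$ nearest to $w$. Now \eqref{eq:velocity} and \eqref{eq:values} give
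\[
\frac{v_{l+1}}{|w-c'|}=\frac{E_1}{E_2}\,\sigma_l\geq\frac\eps{4m}=80\theta.
\]
By \eqref{eq:disc}, $a$ occupies the shell $S'$ with center $c'$ that contains $w$. Thus Lemma \ref{lem:monomial} applies on $S'$ to $F_2$ and $F_3$.

Let $k_i$ and $\beta_i$ be the numbers that the lemma attaches to $F_i$. Then
\[
|E_i-k_i|\leq8\theta,\qquad k_1,k_2,k_3\geq1,\qquad k_2,k_4\leq m.
\]

\textbf{Step 3: The size of $S$ is almost determined.} From \eqref{eq:velocity} and \eqref{eq:values} we obtain $E_1E_3\sigma_l=E_2E_4\sigma_{l+2}$. Hence, by \eqref{eq:drop},
\[
E_1E_3\leq(1-1/K)E_2E_4.
\]
If $k_4=0$, then the right-hand side is at most $8m\theta<1/4\leq E_1E_3$. So $k_4\geq1$, and consequently $(1-32\theta)k_1k_3\leq(1-1/K)k_2k_4$. Since $32\theta<1/K$, we conclude that
\[
k_1k_3<k_2k_4\leq m^2.
\]
Put $x=\log|z-c|$, $y=\log|w-c'|$ and $x'=\log|z'-c|$. Then $|x'-x|\leq1$ by \eqref{eq:close}, while \eqref{eq:values} and Lemma \ref{lem:monomial} give
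\[
|k_1x+\beta_1-k_2y-\beta_2|\leq16\theta,\qquad|k_3y+\beta_3-k_4x'-\beta_4|\leq16\theta.
\]
Eliminating $y$, we find that
\[
\bigl|(k_1k_3-k_2k_4)x+k_3(\beta_1-\beta_2)+k_2(\beta_3-\beta_4)\bigr|\leq2m^2.
\]
The coefficient of $x$ is a non-zero integer. So $x$ is within $2m^2$ of a number that depends only on $(c,c',k_1,k_2,k_3,k_4)$. There are $\lesssim1$ such tuples, and hence $\lesssim1$ possibilities for the occupied shell $S$.
\end{proof}

Now let $a$ be free, so that $r=\lambda$ and $\rho=1$. Choose $\zeta_*$ as in Lemma \ref{lem:linearizer} and from here on write
\[
z_0=\psi(\zeta_*),\qquad z_1=\psi(\lambda\bar\zeta_*),\qquad z_2=\psi(\lambda^2\zeta_*).
\]
Here $z_0$ is a critical point of $p$ and $(z_0,z_1)\in X$. By Proposition \ref{prop:disjoint}(1), the point $(z_1,z_2)=\Psi(\lambda\bar\zeta_*)$ determines $a$. Thus at most $m^2$ free zeroes share the same $z_0$, and at most $m^3$ of them have $z_0\in\cC_0$. We call each of the remaining free zeroes \emph{short} if $z_2\in U(z_0)$, and \emph{long} otherwise.

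\begin{prop}\label{prop:long}
The number of long zeroes is $\lesssim n^{2/3}\log^2n$.
\end{prop}
\begin{proof}
Let $a$ be long, let $c$ be a point of $\cC_0$ nearest to $z_0$, and let $S$ be the shell with center $c$ that contains $z_0$. Denote its size by $e^j$. The path
\[
\Gamma(t)=\psi((1-st)\zeta_*),\qquad0\leq t\leq1+\lambda,
\]
joins $z_0$ to $z_2\notin U(z_0)$. Let $t_1\leq2$ be the first time at which $|\Gamma(t)-z_0|=\eps e^j$. Then $\Gamma([0,t_1])\subset S^*$.

\textbf{Step 1: The shell $S$ is critical.} Put $\xi(t)=\lambda(1-st)\bar\zeta_*$ and $w(t)=\psi(\xi(t))$. Then
\[
\overline{p(\Gamma(t))-p(c)}=q(w(t))-\overline{p(c)}.
\]
The zeroes of $q-\overline{p(c)}$ lie in $\cC_1$, and $|w'(t)|\leq\eps\,d(w(t))$ by \eqref{eq:admissible}. So the right-hand side does not vanish, and its logarithmic derivative has modulus at most $m\eps=1/10$. Hence $S$ is slow. If we had $\nu(p-p(c),S)<\theta$, then Lemma \ref{lem:monomial} would give $p'(z_0)\neq0$. Therefore, $S$ is critical.

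In view of Lemma \ref{lem:slow}, it remains to show that a given shell $S$ arises from $\lesssim n^{2/3}$ long zeroes. After an affine change of the variable $z$, we may assume that $c=0$ and $j=0$. All the arcs $\Gamma([0,t_1])$ then lie in the square $Q=[-3,3]^2$. Set
\[
\Lambda=n^{1/3},\qquad M=50e^\Lambda,\qquad t_0=\frac\eps{4M},\qquad\eta=\frac\eps{4\log(2/t_0)},
\]
and note that $1/\eta\lesssim n^{1/3}$.

\textbf{Step 2: Wide arcs.} Suppose that $t|\Gamma'(t)|\geq\eta$ for some $t\in(0,t_1]$. By Proposition \ref{prop:disjoint}(3), $\psi$ is injective on $\D((1-st)\zeta_*,st/2)$. By Koebe's theorem, $\Omega$ contains $\D(\Gamma(t),\eta/8)$. Corollary \ref{cor:packing} shows that this happens for $\lesssim\eta^{-2}\lesssim n^{2/3}$ zeroes.

\textbf{Step 3: Thin arcs.} For the other zeroes we have $|\Gamma'(t)|<\eta/t$ on $(0,t_1]$. Consider the $\sigma$-compact set
\[
G_a=\{\Gamma(t)\mid0<t\leq t_1,\ |\Gamma'(t)|\geq M\}\subset Q.
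\]
The part of the arc with $t\geq t_0$ has length at most $\eta\log(2/t_0)=\eps/4$. The part with $t\leq t_0$ and $|\Gamma'|<M$ has length at most $Mt_0=\eps/4$. The projection of the whole arc to one of the coordinate axes has length at least $\eps/\sqrt2$. Hence the projection of $G_a$ to that axis has measure at least $\eps/5$.

We claim that
\begin{equation}\label{eq:flat}
\D\bigl(\overline{p(z)},\,M|p'(z)|/8\bigr)\subset q(\Omega_a)\qquad\text{for all }z\in G_a.
\end{equation}
Indeed, let $z=\Gamma(t)$ with $|\Gamma'(t)|\geq M$, and let $\xi=\xi(t)$. The function $\psi$ is injective on $\D(\xi,s)$. By Koebe's theorem and \eqref{eq:admissible}, it maps $\D(\xi,s\lambda/2)$ into $U(\psi(\xi))$. So $q\circ\psi$ is injective on the latter disc, by Lemma \ref{lem:bezoutian}. Furthermore,
\[
q(\psi(\xi))=\overline{p(z)},\qquad s\lambda\,|(q\circ\psi)'(\xi)|=|p'(z)||\Gamma'(t)|\geq M|p'(z)|.
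\]
Another application of Koebe's theorem gives \eqref{eq:flat}.

Let $\ell$ be a horizontal or vertical segment that crosses $Q$ from side to side and avoids the critical points of $p$. Cut it into at most
\[
1+\frac1\Lambda\int_\ell\left|\frac{p''}{p'}\right||dz|
\]
pieces, on each of which $\log|p'|$ varies by at most $\Lambda$. Suppose that a piece $J$ contains a point $z\in G_a$. Then $|p(u)-p(z)|\leq6e^\Lambda|p'(z)|<M|p'(z)|/8$ for all $u\in J$. By \eqref{eq:flat}, the set $q(\Omega_a)$ contains $\overline{p(u)}$ for every $u\in J$. Proposition \ref{prop:disjoint}(2) now shows that $J$ meets at most $m^3$ of the sets $G_a$.

Let $T$ be the number of zeroes treated in this step. We integrate over all horizontal and all vertical segments and obtain
\[
\frac\eps5\,T\leq2m^3\left(6+\frac1\Lambda\iint_Q\left|\frac{p''}{p'}\right|dx\,dy\right).
\]
The function $p''/p'$ is a sum of $n-1$ fractions $1/(z-u)$, and the integral of $1/|z-u|$ over $Q$ is bounded independently of $u$. Therefore, $T\lesssim1+n/\Lambda\lesssim n^{2/3}$.
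\end{proof}

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. If $\deg p=n$, $\deg q=m$ and $n>m\geq1$, then $p-\overline q$ has at most
\[
2m(n-1)+n+Cm^C\,n^{2/3}\log^2n
\]
distinct zeroes.
\end{thm}
\begin{proof}
By Lemma \ref{lem:regular} we may assume that $h$ is regular. For a short zero $a$ we have $(z_1,z_2)=\tau(z_0,z_1)$. Hence $a$ is determined by $(z_0,z_1)$, a point of $X$ over a critical point of $p$. So there are at most $m(n-1)$ short zeroes. Any other negative zero lies in $\cC_1$, or is stopped, or is free with $z_0\in\cC_0$, or is long. By Propositions \ref{prop:stopped} and \ref{prop:long},
\[
N_-\leq m(n-1)+Cm^Cn^{2/3}\log^2n.
\]
The theorem follows from \eqref{eq:signature}.
\end{proof}

\begin{rem}
Proposition \ref{prop:long} is needed only to obtain the coefficient in \eqref{eq:LLL}. There are at most $m^2(n-1)$ free zeroes in total. So Proposition \ref{prop:stopped} alone gives the linear bound $2m^2(n-1)+n+Cm^C\log^2n$.
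\end{rem}

\section{Application to the Maximal Valence}\label{sec:valence}

To see how much is lost in Theorem \ref{thm:main}, we perturb the case $p=q$, in which $\tau$ is a true involution. The family $p=q+\delta z^n$ was used by Lundberg \cite{Lun}, who took $q$ at random and obtained $n\sqrt m$ zeroes. We choose $q$ as in Wilmshurst's intersection of two stars of lines \cite{Wil}, and we claim no priority for this observation.

\begin{prop}\label{prop:lower}
For all $n>m\geq1$ we have $V(n,m)\geq mn$. If $n-m$ is odd, then $V(n,m)\geq(m+1)n$.
\end{prop}
\begin{proof}
Let $q=e^{i\alpha}(z-1)^m$ and $p=q+\delta z^n$ with $\delta>0$, so that $h=2i\im q+\delta z^n$. Put $\phi_k=(k+\frac12)\pi/n$ and $Q_k(t)=q(te^{i\phi_k})$ for $k=0,\ldots,n-1$. For real $t$ we have
\[
h(te^{i\phi_k})=i\bigl(2\im Q_k(t)+(-1)^k\delta t^n\bigr).
\]
Choose $\alpha$ so that $q(0)$ and the leading coefficients of all the $Q_k$ are not real. The zeroes of $Q_k$ lie in the lower half-plane, which is the case of a definite Bezoutian in Hermite's theorem \cite{KreNai}. The argument of $Q_k$ is thus strictly monotone on $\R$, with non-vanishing derivative and total change $m\pi$. So $\im Q_k$ has $m$ simple real zeroes.

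For small $\delta$ they persist as simple real zeroes of the polynomial in parentheses. If $n-m$ is odd, this real polynomial of degree $n$ must have one more real zero. Since $h(0)\neq0$, different lines give different zeroes of $h$.
\end{proof}

Together with Theorem \ref{thm:main}, this gives the order of growth.

\begin{cor}
For every $m\geq1$,
\[
m+1\leq\limsup_{n\to\infty}\frac{V(n,m)}n\leq2m+1.
\]
Moreover, there is an absolute constant $C$, such that $V(n,m)\leq Cm^Cn$ for all $n>m$, and $mn\leq V(n,m)\leq4mn$ whenever $n\geq Cm^C$.
\end{cor}

\subsection{Small Anti-Analytic Degree}

\begin{ex}
For $m=1$, Theorem \ref{thm:main} gives $3n+o(n)$, while the exact value is $3n-2$ by \cite{KS,Gey}. In this case our coefficient $2m+1$ is the correct one.
\end{ex}

\begin{ex}
For $m=2$, an affine change of variable reduces the problem to the equation $p(z)=\bar z^2$. It has at most $5n+O(n^{2/3}\log^2n)$ solutions, and for odd $n$ it can have $3n$. Here, as for every $m\geq2$, we do not know the exact coefficient of $n$.
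\end{ex}

\end{document}
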